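\documentclass[a4paper,english]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fii}{\mathfrak i}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
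\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title[Arithmeticity over two-dimensional local fields]{Arithmeticity of lattices in simple groups over two-dimensional local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analog of Margulis' arithmeticity theorem for simple algebraic groups over \(\bR(\!(t)\!)\), \(\bC(\!(t)\!)\) and the finite extensions of \(\bQ_p(\!(t)\!)\). In rank at least two, a discrete subgroup which has finite-dimensional quotient and is generated by subanalytic families is arithmetic over the function field of an algebraic curve. The dimension of the quotient bounds the genus of the curve.

Neither the assumption on the rank nor the one on the generators can be omitted.
\end{abstract}

\maketitle

\section{Introduction}

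\subsection*{Background and motivation}
Let \(G\) be an absolutely almost simple group of rank at least two over a local field \(K\). By the theorem of Margulis \cite{Mar}, completed in positive characteristic by Venkataramana \cite{Ven}, all lattices in \(G(K)\) are arithmetic. For \(K=\mathbb F_q(\!(t)\!)\), this says that a lattice, which is given only as a group of matrices of Laurent series, comes from a projective curve over \(\mathbb F_q\). In rank one this fails; see \cite{Lub}.

Now replace \(\mathbb F_q\) by \(\bR\), \(\bC\) or a \(p\)-adic field. Then \(K\) is a two-dimensional local field and \(G(K)\) is a formal loop group. Curves still provide large discrete subgroups, and the associated quotients parametrize principal bundles. The two best known examples in \(G(\bC(\!(t)\!))\) come from the projective line. The group \(G(\bC[t^{-1}])\) has countably many orbits on the affine flag variety by the Birkhoff decomposition, and the group of polynomial loops in a compact form of \(G\) is transitive by the Iwasawa decomposition; see \cite{PrS}. Transitive groups of the latter kind also occur in the theory of Garside-like groups \cite{Die1,Die2}. Their counterparts over finite residue fields are studied in \cite{KLT,CS}.

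This paper answers the question whether arithmeticity survives over these fields. Margulis' proof is not available, because \(G(K)\) is not locally compact and has no Haar measure. We know of no earlier arithmeticity theorem in this setting and of no established definition of a lattice, so we give one below. The arithmetic loop groups of Garland \cite{Gar} are objects of a different kind, since they are not \(t\)-adically discrete.

The closest earlier results concern Lie algebras. Ostapenko \cite{Ost} and Abedin \cite{Abe1} showed that a discrete subalgebra of a formal loop algebra which has finite codimension modulo the power series comes from a curve. The difficulty for groups is to find such a subalgebra. Theorem \ref{thm:C} below shows that it need not exist, even for a transitive discrete group generated by a polynomial family.

\subsection*{Content and results}
Let \(\Bbbk\) be \(\bR\) or \(\bQ_p\), let \(\Bbbk'\) be a finite extension of \(\Bbbk\), and put \(K=\Bbbk'(\!(t)\!)\) and \(O=\Bbbk'[\![t]\!]\). Let \(G\subseteq \SL_d\) be a simply connected, absolutely almost simple \(K\)-group of \(K\)-rank \(r\) with Lie algebra \(\fg\). We give \(L\coloneqq G(K)\) the \(t\)-adic topology. After fixing a \(\Bbbk\)-basis of \(\Bbbk'\), a matrix over \(K\) is described by countably many \emph{coefficients} in \(\Bbbk\). We use the following notions for a subgroup \(\Gamma\subseteq L\).

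\begin{itemize}
\item A \emph{family} is a map \(\varphi\colon Z\to L\) with bounded image such that \(Z\subseteq\Bbbk^n\) and all coefficients of \(\varphi\) are subanalytic. We call \(\Gamma\) \emph{tame} if it is generated by the images of countably many families. This holds, for instance, if \(\Gamma\) is generated by the image of a locally bounded, coefficient-wise analytic map on a second countable \(\Bbbk\)-manifold.

\item For a parahoric subgroup \(P\), the set \(L/P\) consists of \(\Bbbk\)-points of a partial affine flag variety. Let \(\dim(\Gamma\backslash L/P)\) be the least \(D\le\infty\) such that some countable union of subanalytic sets of dimension at most \(D\) meets all \(\Gamma\)-orbits in \(L/P\). We call \(\Gamma\) a \emph{lattice} if it is discrete and these dimensions are finite. A discrete group satisfying \(L=\Gamma C\) for a bounded set \(C\) is a lattice, and is called \emph{uniform}.

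\item Let \(X\) be a smooth connected projective curve over \(\Bbbk\) with function field \(E\), and let \(\infty\in X\) be a closed point. Suppose that the completion \(E_\infty\) is identified with \(K\) as a valued field over \(\Bbbk\), and that \(G=H_K\) for an \(E\)-group \(H\). If \(V\) is a finitely generated \(\mathcal O(X\setminus\{\infty\})\)-submodule spanning \(\Lie(H)\), then
\[
\Lambda\coloneqq\{g\in L\mid \Ad(g)V=V\}
\]
is a discrete subgroup of \(L\). We call a lattice \emph{arithmetic} if it is contained in such a group \(\Lambda\).
\end{itemize}

Over a finite residue field, a lattice has finite index in any discrete overgroup, so the last condition is then the usual one. Both examples mentioned above are tame lattices. Our main result is the following.

\begin{maintheorem}\label{thm:A}
If \(r\ge2\), every tame lattice in \(G(K)\) is arithmetic.
\end{maintheorem}

The size of the quotient restricts the arithmetic datum. Write \(\mathrm g(X)\) for the genus of \(X\) over its field of constants.

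\begin{maintheorem}\label{thm:B}
Let \(r\ge 2\) and let \(\Gamma\) be a tame lattice. The datum \((X,H)\) in Theorem \ref{thm:A} can be chosen such that:
\begin{enumerate}
\item \((\mathrm g(X)-1)\dim G\le\dim(\Gamma\backslash L/P)\) for all parahoric subgroups \(P\). In particular, \(\mathrm g(X)\le1\) if \(\Gamma\) has countably many orbits on some \(L/P\).
\item If \(\Gamma\) is uniform, \(H\) is anisotropic over \(E\).
\end{enumerate}
\end{maintheorem}

Thus every Iwasawa-type factorization \(L=\Gamma P\) with \(\Gamma\) tame and discrete comes from a curve of genus zero or one. Furthermore, quadratic forms in at least nine variables over the function field of a \(p\)-adic curve are isotropic \cite{PaS,Lee}. Hence, for \(\Bbbk=\bQ_p\), groups of type \(B_n\) with \(n\ge4\) and \(r\ge2\) contain no tame uniform lattice.

Both assumptions of Theorem \ref{thm:A} are needed.

\begin{maintheorem}\label{thm:C}
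In each of the following cases there is a non-arithmetic uniform lattice \(\Gamma\subseteq\SL_n(K)\) which acts simply transitively on \(\SL_n(K)/\SL_n(O)\):
\begin{enumerate}
\item \(n=2\) and \(\Gamma\) is tame;
\item \(n\ge3\) and \(\Gamma\) is a free group.
\end{enumerate}
\end{maintheorem}

Let us outline the proof of Theorem \ref{thm:A}. The quotient \(\Gamma\backslash L\) need not be a manifold in any sense. Using the tools recalled in Section \ref{sec:prelim}, we attach in Section \ref{sec:orbits} a field of invariants to each of its points. At certain points, which we call stable, all standard parahoric Lie algebras act on this field by derivations. If \(r\ge2\), every Serre relation of \(\fg\) takes place inside a single parahoric Lie algebra. Therefore, these actions glue to an action of \(\fg\), and its isotropy algebra is discrete; see Section \ref{sec:lie}. In Section \ref{sec:connect}, we show that the stable chambers form a non-empty connected subset of the building. This forces \(\Gamma\) to normalize the isotropy algebra. The curve is constructed in Section \ref{sec:geom}, and Theorem \ref{thm:C} is proven in Section \ref{sec:examples}.

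\subsection*{Notation and conventions}
The notation above is kept throughout. Further conventions are collected in Appendix \ref{sec:notation}.

\section{Buildings, generic points and derivations}\label{sec:prelim}
From here to the end of Section \ref{sec:geom}, we assume that \(r\ge2\) and that \(\Gamma\) is a tame lattice.

\subsection{Survey on parahoric subgroups}\label{sec:building}
Let \(S\) be the set of the \(r+1\) simple reflections of the affine Weyl group. For \(J\subsetneq S\), let \(P_J\) be the standard parahoric subgroup and \(\fp_J\subseteq\fg\) its Lie algebra, which is an \(O\)-lattice. Put \(I=P_\emptyset\) and \(\fii=\fp_\emptyset\). The chambers of the Bruhat--Tits building are the elements of \(L/I\), and the \(s\)-panels are the fibers of \(L/I\to L/P_s\). The congruence subgroups \(I_n\subseteq I\) have Lie algebras \(\fii_n=t^n\fii\) and form a basis of neighbourhoods of \(1\).

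The letter \(Q\) will denote one of the groups \(P_J\) or \(I_n\), and \(\fq\) its Lie algebra. We need the following standard facts.

\begin{enumerate}
\item[(B1)] Apartments are Euclidean spaces of dimension \(r\) tiled by congruent simplices, and each \(J\subsetneq S\) generates a finite group. Given a half-apartment and a panel on its boundary, the pointwise stabilizer of the half-apartment is transitive on those chambers of the panel which lie outside of it. See \cite{BT,Tit}.

\item[(B2)] \(Q\) is the group of \(\Bbbk\)-points of a pro-algebraic group. The quotient of the loop group by this group is an ind-scheme \(\cF_Q\) of ind-finite type over \(\Bbbk\) with \(L/Q\subseteq\cF_Q(\Bbbk)\). Left translation identifies its tangent space at \(gQ\) with \(\fg/\fq\). For \(Q'\subseteq Q\), the map \(\cF_{Q'}\to\cF_Q\) is smooth of relative dimension \(\dim(\fq/\fq')\). The action of a bounded subset of \(L\) on a subscheme of finite type involves only finitely many coefficients. See \cite[Section 1]{PR}.

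\item[(B3)] For a suitable finite Galois extension \(\Bbbk_1/\Bbbk\), the algebra \(\fg\otimes_\Bbbk\Bbbk_1\) is a finite product of completed, possibly twisted, loop algebras. Each factor is the completion of a derived affine Kac--Moody algebra modulo its center. One can choose Chevalley generators \(e_i,f_i,h_i\) of the product and a partition \(\widetilde S_\emptyset\sqcup\bigsqcup_{s\in S}\widetilde S_s\) of their index set such that \(\fp_J\otimes\Bbbk_1\) is topologically generated by all \(e_i\), all \(h_i\), and the \(f_i\) with \(i\in\widetilde S_\emptyset\cup\bigcup_{s\in J}\widetilde S_s\). This is unramified descent \cite{BT,Tit} combined with \cite[Chapters 7 and 8]{Kac}; see also \cite[Section 9]{PR}.
\end{enumerate}

By (B3), the algebras \(\fp_s\) with \(s\in J\) generate \(\fp_J\) if \(J\ne\emptyset\), and those with \(s\in S\) generate \(\fg\).

\subsection{Survey on definable closure}\label{sec:dcl}
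Products and inverses of families are families. Hence \(\Gamma\) is the union of the images of a countable collection of families which is closed under these operations. From now on, ``family'' refers to a member of this collection.

Subanalytic sets are closed under first-order definitions and admit subanalytic Skolem functions. Moreover, a subanalytic function on \(\Bbbk^n\) is analytic outside a closed, nowhere dense, subanalytic set; see \cite{DD,Dri}. We can therefore expand the field \(\Bbbk\) by \emph{countably many} subanalytic sets and constants in such a way that:
\begin{itemize}
\item The resulting structure has definable Skolem functions, and the exceptional set of a \(\emptyset\)-definable function can be chosen \(\emptyset\)-definable;
\item All families are \(\emptyset\)-definable, as are subanalytic sets which realize the numbers \(\dim(\Gamma\backslash L/P_J)\);
\item \(\Bbbk'\), \(G\) and all objects in (B2) and (B3) are defined over the definable closure \(\Bbbk_0\) of \(\emptyset\).
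\end{itemize}

A \emph{base} is a countable, definably closed subfield of \(\Bbbk\). The letters \(A\) and \(B\) denote bases. If \(a\) is a tuple, a matrix over \(K\), or a point of \(\cF_Q(\Bbbk)\), then \(A(a)\) is the base generated by \(A\) and the entries, coefficients or affine coordinates of \(a\). We say that \(a\) is \emph{defined over} \(A\) if \(A(a)=A\).

Our structure is o-minimal or \(P\)-minimal \cite{DD,DHM}. This has the following consequences; see \cite{Dri,HM}.
\begin{enumerate}
\item[(D1)] Definable closure is a pregeometry. We write \(\dim(a/A)\) for the rank of \(A(a)\) over \(A\) and use the associated symmetric notion of \emph{independence}. The points of a finite \(A\)-definable set are defined over \(A\). An infinite definable subset of \(\Bbbk\) has interior points, so it contains a rational number.

\item[(D2)] For a finite tuple \(a\), the least dimension of an \(A\)-definable set containing \(a\) is \(\dim(a/A)\). Such a set is an analytic manifold near \(a\). Its germ at \(a\) is the \emph{locus} \(\loc(a/A)\). Every \(A\)-definable condition satisfied by \(a\) holds on \(\loc(a/A)\), and every \(A\)-definable map defined at \(a\) is analytic on \(\loc(a/A)\).

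\item[(D3)] For \(B\supseteq A\), there are points \(a'\) on \(\loc(a/A)\), arbitrarily close to \(a\), with \(\dim(a'/B)=\dim(a/A)\). We call them \emph{generic over} \(B\). They exist because bases are countable.
\end{enumerate}

\subsection{Derivations}\label{sec:derivations}
Following Fornasiero and Kaplan \cite{FK}, let \(\cD_A\) be the \(\Bbbk\)-vector space of maps \(\delta\colon\Bbbk\to\Bbbk\) such that
\[
\delta(f(a))=\sum_j\partial_jf(a)\,\delta a_j
\]
whenever \(f\) is \(A\)-definable and analytic near \(a\). These maps are \(A\)-linear field derivations, and \(\cD_A\) is closed under commutators.

An element of \(\cD_A\) is determined by its values on a basis of the pregeometry over \(A\), and these values are arbitrary. Indeed, the displayed formula then defines \(\delta\) unambiguously by (D2), and the chain rule gives the formula in general. It follows that:
\begin{itemize}
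\item \(\{\delta a\mid\delta\in\cD_A\}\) is the tangent space of \(\loc(a/A)\) at \(a\);
\item \(\cD_B=\{\delta\in\cD_A\mid\delta B=0\}\) for \(B\supseteq A\);
\item \(B\) is independent of \(a\) over \(A\) if and only if each \(\delta\in\cD_A\) agrees on \(A(a)\) with an element of \(\cD_B\).
\end{itemize}

We apply derivations to matrices coefficient-wise. We say that \(\delta\) \emph{realizes} \(\xi\in\fg\) at \(g\in L\) if \(\delta g=g\xi\), and put
\[
\ft_A(g)\coloneqq\{g^{-1}\delta g\mid\delta\in\cD_A\}\subseteq\fg .
\]
This \(\Bbbk\)-subspace is closed, since it is a continuous image of a linearly compact space. The tangent vector \(\delta(gQ)\) is the class of \(g^{-1}\delta g\) in \(\fg/\fq\). Therefore,
\begin{equation}\label{eq:tangent}
\dim(gQ/A)=\dim\big((\ft_A(g)+\fq)/\fq\big),\qquad \delta\in\cD_{A(gQ)}\iff g^{-1}\delta g\in\fq
\end{equation}
for \(\delta\in\cD_A\). Moreover, \(B\supseteq A\) is independent of \(g\) over \(A\) if and only if \(\ft_B(g)=\ft_A(g)\).

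Let \(\fg_A\subseteq\fg\) and \(\fp_{J,A}\subseteq\fp_J\) be the \(A\)-forms consisting of the elements defined over \(A\). If \(\delta,\delta'\in\cD_A\) realize \(\xi,\xi'\in\fg_A\) at \(g\), then \(\delta\delta'g=g\xi\xi'\), so
\begin{equation}\label{eq:bracket}
[\delta,\delta']\,g=g\,[\xi,\xi'].
\end{equation}

Let \(M\) be a pro-algebraic subgroup of a parahoric subgroup, both defined over \(A\). An element \(b\in M\) is \emph{generic in \(M\) over} \(A\) if \(\ft_A(b)=\Lie(M)\). Such elements exist. Indeed, \(M\) is an inverse limit of algebraic groups along surjections with unipotent kernels, so generic points can be lifted step by step to generic points.

Finally, we call \(g\in L\) \emph{\(Q\)-generic over} \(A\) if \(\fq\subseteq\ft_A(g)\). Every coset \(gQ\) contains such elements, namely \(gb\) for \(b\) generic in \(Q\) over \(A(g)\).

\section{Fields of definition of orbits}\label{sec:orbits}

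\subsection{Reduced representatives}
We call \(x\in L/Q\) \emph{minimal over} \(A\) if \(\dim(x/A)\le\dim(\gamma x/A)\) for all \(\gamma\in\Gamma\). A minimal point of \(L/P_J\) has dimension at most \(\dim(\Gamma\backslash L/P_J)\).

\begin{lemma}\label{lem:minimal}
Let \(x\in L/Q\) be minimal over \(A\).
\begin{enumerate}
\item For every \(x'\in\Gamma x\) there is \(\gamma\in\Gamma\), defined over \(A(x')\), with \(\gamma x'=x\). In particular, \(A(x)\subseteq A(x')\).
\item For every family \(\psi\) there is an \(A\)-definable neighbourhood \(U\) of \(x\) in \(\loc(x/A)\) such that \(u,u'\in U\) and \(u'\in\im(\psi)u\) imply \(u=u'\).
\end{enumerate}
\end{lemma}

\begin{proof}
Put \(e=\dim(x/A)\). Represent \(\loc(x/A)\) by an \(A\)-definable set \(Y\) on which \(e\) of the coordinates define an injective map. We claim that \(Y\cap\im(\psi)x'\) is finite for all \(x'\in\Gamma x\) and all families \(\psi\). Otherwise, one of the \(e\) coordinates would take infinitely many values on this set, and hence a rational value by (D1). This would give a point of \(\Gamma x\) of dimension less than \(e\).

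For (1), choose \(\psi\) with \(x\in\im(\psi)x'\). Then \(x\) lies in a finite \(A(x')\)-definable set, so it is defined over \(A(x')\). A Skolem function provides \(z\) over \(A(x')\) with \(\psi(z)x'=x\).

For (2), the claim allows us to shrink \(Y\), by intersecting it with a rational box, until \(Y\cap\im(\psi)x\subseteq\{x\}\). The set \(U=\{u\in Y\mid Y\cap\im(\psi)u\subseteq\{u\}\}\) is \(A\)-definable and contains \(x\). It is a neighbourhood of \(x\) by (D2).
\end{proof}

We call \(g\in L\) \emph{reduced of level \(m\) over} \(A\) if \(\Gamma\cap gI_mg^{-1}=\{1\}\) and \(gI_m\) is minimal over \(A\). Since \(\Gamma\) is discrete, every orbit \(\Gamma g\) contains reduced elements. If \(g\) is reduced of level \(m\), then \(\gamma^{-1}\) is the only element of \(\Gamma\) which maps \(\gamma gI_m\) to \(gI_m\). So Lemma \ref{lem:minimal}.(1) gives
\begin{equation}\label{eq:gamma}
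\gamma\textnormal{ is defined over }A(\gamma gI_m)\textnormal{ for all }\gamma\in\Gamma.
\end{equation}
Together with \eqref{eq:tangent}, this has three consequences.
\begin{enumerate}
\item[(R1)] \(g\) is reduced of every level \(n\ge m\) and over every base \(B\supseteq A\).
\item[(R2)] \(A(g)\subseteq A(\gamma g)\) for all \(\gamma\in\Gamma\).
\item[(R3)] If \(\delta\in\cD_A\) realizes \(\xi\in\fii_m\) at \(\gamma g\), then \(\delta\gamma=0\), so \(\delta\) realizes \(\xi\) at \(g\).
\end{enumerate}

For arbitrary \(g\in L\), we define the \emph{orbit field}
\[
F_A(g)\coloneqq\bigcap_{\gamma\in\Gamma}A(\gamma g).
\]
By (R2), it equals \(A(h)\) for any reduced \(h\in\Gamma g\). If \(\ft_A(g)\) is open, so is \(\ft_A(h)\) by (R3). In this case we put
\[
\kappa_A(g)\coloneqq\dim(\ft_A(h)/\fii_n)-\dim(\fii/\fii_n)\qquad\textnormal{for }n\gg0 .
\]
This number does not depend on \(n\). It does not depend on \(h\) either, because the first term is the least dimension of a point in the orbit of \(gI_n\). The same description shows that
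\begin{equation}\label{eq:bound}
\kappa_A(g)\le D\coloneqq\dim(\Gamma\backslash L/I).
\end{equation}

\subsection{Generic orbits}
For \(J\subsetneq S\), we call the orbit \(\Gamma g\) \emph{\(J\)-generic over} \(A\) if it contains an element which is \(P_J\)-generic over \(A\). This property is preserved if \(J\) or \(A\) is made smaller.

\begin{lemma}\label{lem:translate}
Let \(b\in P_J\) be defined over \(A\). Then \(F_A(gb)=F_A(g)\). For \(J\subseteq J'\subsetneq S\), the orbit \(\Gamma gb\) is \(J'\)-generic over \(A\) if and only if \(\Gamma g\) is. If \(\ft_A(g)\) is open, then \(\kappa_A(gb)=\kappa_A(g)\).
\end{lemma}

\begin{proof}
For all \(h\in L\) we have \(A(hb)=A(h)\) and \(\ft_A(hb)=\Ad(b)^{-1}\ft_A(h)\). This gives the first two statements.

Let \(h\in\Gamma g\) be reduced of level \(m\) and choose \(n\) with \(bI_nb^{-1}\subseteq I_m\). The point \(\gamma hI_m\), and hence \(\gamma\), is defined over \(A(\gamma hbI_n)\). So \(hb\) is reduced of level \(n\). The last statement follows because \(\fii_n\) and \(\Ad(b)\fii_n\) have the same codimension in \(\fp_J\).
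\end{proof}

\begin{lemma}\label{lem:base}
Let \(A\subseteq B\).
\begin{enumerate}
\item If \(\ft_B(g)\) is open, then \(\kappa_B(g)\le\kappa_A(g)\). Equality holds if and only if \(B\) is independent of \(F_A(g)\) over \(A\).
\item If \(B\) is independent of \(F_A(g)\) over \(A\) and \(\Gamma g\) is \(J\)-generic over \(A\), then \(\Gamma g\) is \(J\)-generic over \(B\).
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that \(g\) is reduced of level \(m\) over \(A\), and hence over \(B\). Then (1) follows from \(\ft_B(g)\subseteq\ft_A(g)\).

For (2), choose a family \(\varphi\) and a parameter \(z\) such that \(\varphi(z)g\) is \(P_J\)-generic over \(A\). By (R3) and independence, \(\fii_m\subseteq\ft_A(g)=\ft_B(g)\). Put \(x=gI_m\) and \(Y=\loc((z,x)/A)\), and consider
\[
\Phi\colon Y\longrightarrow\cF_{I_m},\qquad (z',x')\longmapsto\varphi(z')x'.
\]
At \((z,x)\), the image of \(d\Phi\) is \((\ft_A(\varphi(z)g)+\fii_m)/\fii_m\). So it contains the tangent space to the fiber of \(\cF_{I_m}\to\cF_{P_J}\). This is an \(A\)-definable condition, and therefore it holds at all nearby points of \(Y\).

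Choose \(z'\) near \(z\) on \(\loc(z/A(x))\) and generic over \(B(g)\), and put \(g'=\varphi(z')g\). Then \((z',x)\in Y\) and
\[
\dim((z',x)/B)=\dim(z/A(x))+\dim(x/A)=\dim Y .
\]
Thus \(Y\) represents \(\loc((z',x)/B)\), which gives \(\fp_J\subseteq\ft_B(g')+\fii_m\). Furthermore, \(z'\) is independent of \(g\) over \(B(x)\). Hence each \(\xi\in\fii_m=\ft_{B(x)}(g)\) is realized at \(g\) by an element of \(\cD_B\) which kills \(z'\). This derivation realizes \(\xi\) at \(g'\) as well. We conclude that \(\fp_J\subseteq\ft_B(g')\).
\end{proof}

We will use the following observation twice. Let \(\sigma\) be a minimal point in the orbit of \(gP_J\) and let \(J'\subseteq J\). Then
\begin{equation}\label{eq:insigma}
\Gamma g\textnormal{ is }J'\textnormal{-generic}\ \Longrightarrow\ \Gamma g\cap\sigma\textnormal{ contains a }P_{J'}\textnormal{-generic element}.
\end{equation}
Indeed, let \(h\in\Gamma g\) be \(P_{J'}\)-generic. By Lemma \ref{lem:minimal}, \(\gamma h\in\sigma\) for some \(\gamma\) defined over \(A(hP_J)\). Derivations which realize elements of \(\fp_{J'}\) at \(h\) kill \(\gamma\) by \eqref{eq:tangent}.

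\begin{proposition}\label{prop:generate}
Let \(\emptyset\ne J\subsetneq S\). If \(\Gamma g\) is \(s\)-generic over \(A\) for all \(s\in J\), then it is \(J\)-generic over \(A\).
\end{proposition}

\begin{proof}
Choose \(\sigma\) as above and \(P_s\)-generic elements \(g_s\in\Gamma g\cap\sigma\) for \(s\in J\). By \eqref{eq:tangent}, they remain \(P_s\)-generic over \(A(\sigma)\), so we may assume that \(\sigma\) is defined over \(A\). Let \(\Gamma_\sigma\) be the stabilizer of \(\sigma\), let \(B\) be the base generated by \(A\) and all \(g_s\), and fix \(s_0\in J\). We first construct one element which is \(P_s\)-generic for all \(s\in J\).

For every \(\mu=\varphi(z)\in\Gamma_\sigma\) there is \(\mu'\in\Gamma_\sigma\) with \(\dim(\mu'/B)\ge\dim(\mu/A)\). Indeed, finitely many coefficients of \(\varphi\) define a map of rank \(\dim(\mu/A)\) on \(\loc(z/A)\), and we can take \(\mu'=\varphi(z')\) for a nearby point \(z'\) of this locus which is generic over \(B\).

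On the other hand, let \(m\) be so large that \(g_{s_0}I_m\) has trivial stabilizer in \(\Gamma\). Any \(\mu'\in\Gamma_\sigma\) is then defined over \(B(\mu'g_{s_0}I_m)\), and the point \(\mu'g_{s_0}I_m\) lies in the fiber over \(\sigma\). So \(\dim(\mu'/B)\le\dim(\fp_J/\fii_m)\).

Consequently, \(e\coloneqq\max\{\dim(\mu/A)\mid\mu\in\Gamma_\sigma\}\) exists, and some \(\mu\in\Gamma_\sigma\) satisfies \(\dim(\mu/B)=e\). Put \(h=\mu g_{s_0}\) and write \(h=\mu_sg_s\). Then \(\mu_s\in\Gamma_\sigma\) and
\[
\dim(\mu_s/B)=e\ge\dim(\mu_s/A),
\]
so \(\mu_s\) is independent of \(B\) over \(A\). Each element of \(\fp_s\) can therefore be realized at \(g_s\) by a derivation killing \(\mu_s\). This shows \(\fp_s\subseteq\ft_A(h)\) for all \(s\in J\).

By \eqref{eq:bracket}, \(\ft_A(h)\cap\fg_A\) is a Lie algebra. Its closed \(\Bbbk\)-span is a Lie algebra inside \(\ft_A(h)\) which contains \(\fp_s\) for all \(s\in J\). Hence \(\fp_J\subseteq\ft_A(h)\).
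\end{proof}

\section{The Lie algebra of a stable orbit}\label{sec:lie}
We call \(\Gamma g\) \emph{stable over} \(A\) if it is \(s\)-generic for all \(s\in S\). By Proposition \ref{prop:generate}, it is then \(J\)-generic for all \(J\subsetneq S\). Fix a stable orbit and write \(F=F_A(g)\).

Let \(\cD(F)\) be the Lie algebra over \(A\) formed by the restrictions to \(F\) of those \(\delta\in\cD_A\) which preserve \(F\). We give it the topology of pointwise convergence, where \(F\) is discrete. This topology is Hausdorff and the bracket is separately continuous.

\subsection{The action of the parahoric Lie algebras}

\begin{lemma}\label{lem:action}
Let \(h\in\Gamma g\) be \(P_J\)-generic and let \(\delta\in\cD_A\) realize \(\xi\in\fp_{J,A}\) at \(h\). Then \(\delta F\subseteq F\), and \(\rho_J(\xi)\coloneqq\delta|_F\) does not depend on \(h\) or \(\delta\).
\end{lemma}

\begin{proof}
We may assume that \(g\) is reduced of level \(m\). Let \(n\ge m\), \(x=gI_n\) and \(y=hI_n\). Since \(F\) is the union of the bases \(A(gI_n)\), it suffices to show that the tangent vector \(\delta x\) is defined over \(F\) and independent of \(h\) and \(\delta\).

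By Lemma \ref{lem:minimal}.(1) and the existence of Skolem functions, there are a family \(\varphi\) and an \(A\)-definable map \(z\) with \(\varphi(z(y))y=x\). By (D2), the formula \(\pi(y')=\varphi(z(y'))y'\) defines an analytic map \(\pi\colon\loc(y/A)\to\loc(x/A)\), and \(\delta x=d\pi(\delta y)\).

The fiber of \(\cF_{I_n}\to\cF_{P_J}\) over the base point is a smooth variety over \(A\). Using \'etale coordinates, choose in it an \(A\)-definable analytic curve \(c(\tau)\) with \(c(0)=I_n\) and \(c'(0)=\xi+\fii_n\). This choice does not involve \(h\). Since \(h\) is \(P_J\)-generic, \(\loc(y/A(hP_J))\) is open in the fiber over \(hP_J\). So \(hc(\tau)\) lies on \(\loc(y/A)\) for small \(\tau\), and \(u(\tau)\coloneqq\pi(hc(\tau))\) is an analytic curve on \(\loc(x/A)\). It satisfies
\[
u(0)=x,\qquad u'(0)=\delta x,\qquad u(\tau)\in\im(\psi)\,gc(\tau),
\]
where \(\psi\) is a family whose image contains \(\im(\varphi)hg^{-1}\).

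Apply Lemma \ref{lem:minimal}.(2) to the family \(\psi\psi^{-1}\). For small \(\tau\), it shows that \(u(\tau)\) is the only point of \(U\cap\im(\psi)gc(\tau)\). Hence the germ of \(u\) is definable over \(A(g)=F\), and so is \(u'(0)\).

A second choice of \(h\) and \(\delta\) leads to a curve \(\widetilde u\) and a family \(\widetilde\psi\). Lemma \ref{lem:minimal}.(2), applied to \(\widetilde\psi\psi^{-1}\), gives \(\widetilde u(\tau)=u(\tau)\) for small \(\tau\).
\end{proof}

By \eqref{eq:bracket}, the maps \(\rho_J\colon\fp_{J,A}\to\cD(F)\) are Lie algebra homomorphisms. They are compatible with the inclusions between the \(\fp_{J,A}\), since a \(P_J\)-generic element is \(P_{J'}\)-generic for \(J'\subseteq J\). They are continuous, since for reduced \(g\), large \(n\) and \(\xi\in\fii_n\), the derivation \(\rho_J(\xi)\) kills \(A(gI_n)\) by (R3).

\subsection{Gluing the actions}
The next statement is an infinitesimal form of the Curtis--Tits principle.

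\begin{proposition}\label{prop:glue}
There is a unique homomorphism \(\rho\colon\fg_A\to\cD(F)\) which extends all \(\rho_J\).
\end{proposition}

\begin{proof}
Uniqueness holds because the \(\fp_{s,A}\) generate \(\fg_A\), and it remains true after a finite extension of \(A\). By Galois descent, we may therefore extend scalars on both sides and assume that the Chevalley generators from (B3) lie in \(\fg_A\). Let \(\fg'\) be the dense subalgebra which they generate.

By the Gabber--Kac theorem \cite[Theorem 9.11]{Kac}, a derived symmetrizable Kac--Moody algebra is presented by the Chevalley and Serre relations. Each of these relations involves at most two indices. So it takes place in \(\fp_{J,A}\) for some \(J\) with \(|J|\le2\), and such a set \(J\) is a proper subset of \(S\) because \(r\ge2\). Hence the images of \(e_i,f_i,h_i\) in \(\cD(F)\) satisfy all these relations. The center of the Kac--Moody algebra consists of linear combinations of the \(h_i\) which already vanish in \(\fp_{\emptyset,A}\). We obtain a homomorphism \(\rho'\colon\fg'\to\cD(F)\).

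The maps \(\rho'\) and \(\rho_J\) agree on the generators of \(\fg'\cap\fp_{J,A}\), and this subalgebra is dense in \(\fp_{J,A}\). Since \(\fg_A=\fg'+\fp_{\emptyset,A}\), the maps \(\rho'\) and \(\rho_\emptyset\) glue to a continuous linear map \(\rho\). By density, \(\rho\) extends all \(\rho_J\) and preserves brackets.
\end{proof}

\subsection{The isotropy algebra}
For \(f\in F\), the map \(\xi\mapsto\rho(\xi)f\) vanishes on an open subspace of \(\fg_A\). It therefore extends uniquely to a \(\Bbbk\)-linear map \(\omega_f\colon\fg\to\Bbbk\) with open kernel. Linearity and continuity give the following two facts.
\begin{enumerate}
\item[(W1)] If \(h\in\Gamma g\) is \(P_J\)-generic and \(\delta\in\cD_A\) realizes \(\xi\in\fp_J\) at \(h\), then \(\omega_f(\xi)=\delta f\) for all \(f\in F\).
\item[(W2)] For every \(\xi\in\fg\) there is \(\delta\in\cD_A\) with \(\omega_f(\xi)=\delta f\) for all \(f\in F\). This uses that \(\fg_A\) and \(\fii\) span \(\fg\) over \(\Bbbk\).
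\end{enumerate}
We define
\[
W_A(g)\coloneqq\bigcap_{f\in F}\ker\omega_f\qquad\textnormal{and}\qquad V_A(g)\coloneqq\Ad(g)W_A(g).
\]
The space \(W_A(g)\) depends only on the orbit. Hence
\begin{equation}\label{eq:equivariance}
V_A(\gamma g)=\Ad(\gamma)V_A(g)\qquad\textnormal{for all }\gamma\in\Gamma.
\end{equation}

\begin{proposition}\label{prop:W}
The following is true for \(W=W_A(g)\):
\begin{enumerate}
\item \(W\) is a Lie subalgebra of \(\fg\) over \(\Bbbk\);
\item \(W\cap\fii_m=\{0\}\) for some \(m\);
\item \(\dim(\fg/(W+\fp_J))\le\dim(\Gamma\backslash L/P_J)\) for all \(J\subsetneq S\).
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (1)]
Let \((\xi_j)\) be a topological \(\Bbbk\)-basis of \(\fg\) contained in \(\fg_A\), obtained by multiplying a \(\Bbbk(\!(t)\!)\)-basis with the powers of \(t\). Since \(\rho\) is a homomorphism, elements \(\xi=\sum a_j\xi_j\) and \(\eta=\sum b_j\xi_j\) of \(\fg\) satisfy
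\[
\omega_f([\xi,\eta])=\sum_j\Big(b_j\,\omega_{\rho(\xi_j)f}(\xi)-a_j\,\omega_{\rho(\xi_j)f}(\eta)\Big).
\]
The sum is finite by the continuity of \(\rho\), and it vanishes for \(\xi,\eta\in W\).
\end{proof}

\begin{proof}[Proof of (2)]
Let \(g\) be reduced of level \(m\) and \(\xi\in W\cap\fii_m\). Choose \(\delta\) which realizes \(\xi\) at an \(I\)-generic element of \(\Gamma g\). It kills \(F=A(g)\) by (W1), and \(\delta g=g\xi\) by (R3). So \(\xi=0\).
\end{proof}

\begin{proof}[Proof of (3)]
Let \(\sigma\) be a minimal point in the orbit of \(gP_J\). Then \(A(\sigma)\subseteq F\) by Lemma \ref{lem:minimal}. Choose a basis \(f_1,\dots,f_e\) of \(A(\sigma)\) over \(A\) in the sense of (D1), so that \(e\le\dim(\Gamma\backslash L/P_J)\). By \eqref{eq:insigma}, there is a \(P_J\)-generic \(h\in\Gamma g\cap\sigma\).

Suppose that \(\omega_{f_j}(\xi)=0\) for \(j=1,\dots,e\), and take \(\delta\) as in (W2). Then \(\delta\) kills \(A(\sigma)\), so \(\eta\coloneqq h^{-1}\delta h\) lies in \(\fp_J\) by \eqref{eq:tangent}. Now (W1) gives \(\xi-\eta\in W\). Thus \(W+\fp_J\) contains a subspace of codimension at most \(e\).
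\end{proof}

\begin{lemma}\label{lem:V}
Let \(\Gamma g\) be stable over \(B\).
\begin{enumerate}
\item \(V_A(g)=V_B(g)\) for all \(A\subseteq B\).
\item If \(b\in P_s\) is defined over \(B\), then \(\Gamma gb\) is stable over \(B\) and \(V_B(gb)=V_B(g)\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Denote the two actions by \(\rho^A\) and \(\rho^B\). By construction, \(\rho^B(\xi)\) restricts to \(\rho^A(\xi)\) on \(F_A(g)\) for \(\xi\in\fp_{J,A}\). Since these algebras generate \(\fg_A\), the same holds for all \(\xi\in\fg_A\). So for \(f\in F_A(g)\), the functional \(\omega_f\) is the same over both bases. By (R1), \(F_B(g)\) is generated by \(B\) and \(F_A(g)\). Hence an element of \(\cD_B\) which kills \(F_A(g)\) kills \(F_B(g)\), and (W2) gives \(W_A(g)=W_B(g)\).

(2) Every \(s'\in S\) lies in the proper subset \(J=\{s,s'\}\), and \(\Gamma gb\) is \(J\)-generic by Lemma \ref{lem:translate}. So it is stable. If \(\delta\in\cD_B\) realizes \(\xi\) at \(h\), it realizes \(\Ad(b)^{-1}\xi\) at \(hb\). Therefore, the actions \(\rho\) and \(\widetilde\rho\) attached to \(\Gamma g\) and \(\Gamma gb\) satisfy \(\widetilde\rho\circ\Ad(b)^{-1}=\rho\) on all these \(\fp_{J,B}\), and hence on \(\fg_B\). This gives \(W_B(gb)=\Ad(b)^{-1}W_B(g)\).
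\end{proof}

\section{Connectivity of the set of stable chambers}\label{sec:connect}
The aim of this section is the following result.

\begin{theorem}\label{thm:invariant}
There are an \(\Ad(\Gamma)\)-invariant discrete \(\Bbbk\)-subalgebra \(V\subseteq\fg\) and an element \(g\in L\) such that
\[
\dim\big(\fg/(V+\Ad(g)\fp_J)\big)\le\dim(\Gamma\backslash L/P_J)\qquad\textnormal{for all }J\subsetneq S.
\]
\end{theorem}

From now on, the base is \(\Bbbk_0\) whenever it is omitted. We write \(S(g)\) for the set of \(s\in S\) such that \(\Gamma g\) is \(s\)-generic.

\subsection{Invariants of chambers}
For a chamber \(y\), choose an \(I\)-generic \(g\in y\) and put \(S(y)=S(g)\) and \(\kappa(y)=\kappa(g)\). We call \(y\) \emph{stable} if \(S(y)=S\), and then put \(V(y)=V(g)\).

Let us check that the choice of \(g\) is irrelevant. Take \(b\) generic in \(I\) over \(\Bbbk_0(g)\). Then \(B=\Bbbk_0(b)\) is independent of \(g\). It is also independent of \(gb\), because
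\[
\ft(gb)\subseteq\Ad(b)^{-1}\ft(g)+\fii=\Ad(b)^{-1}\ft(g)=\ft_B(gb).
\]
By Lemmas \ref{lem:translate}, \ref{lem:base} and \ref{lem:V}, the elements \(g\) and \(gb\) have the same invariants. If \(g'\in y\) is a second \(I\)-generic element, take \(b\) generic over \(\Bbbk_0(g,g')\). Then \(gb=g'b'\) with \(b'\) generic in \(I\) over the same base, so \(g\) and \(g'\) have the same invariants.

Given \(\gamma\in\Gamma\), we can choose \(g\in y\) to be \(I\)-generic over \(\Bbbk_0(\gamma)\). Then \(\gamma g\) is \(I\)-generic too. Hence \(\Gamma\) permutes the stable chambers, and \eqref{eq:equivariance} becomes
\begin{equation}\label{eq:chamberequiv}
V(\gamma y)=\Ad(\gamma)V(y).
\end{equation}

\subsection{Generic galleries}
A pair \((y,y')\) of chambers in a common \(s\)-panel is called a \emph{generic step of type \(s\)} if \(\dim(y'/\Bbbk_0(y))=\dim(\fp_s/\fii)\).

\begin{lemma}\label{lem:step}
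Let \((y,y')\) be a generic step of type \(s\).
\begin{enumerate}
\item \(\kappa(y')\ge\kappa(y)\), and equality implies \(s\in S(y)\).
\item If \(s\in S(y)\), then \(S(y)\subseteq S(y')\).
\item If \(y\) is stable, then \(y'\) is stable and \(V(y')=V(y)\).
\end{enumerate}
Furthermore, \(V\) takes the same value on any two adjacent stable chambers.
\end{lemma}

\begin{proof}
Choose \(g\in y\) which is \(I\)-generic over \(\Bbbk_0(y,y')\), and then \(g'\in y'\) which is \(I\)-generic over \(\Bbbk_0(g,y')\). By \eqref{eq:tangent}, \(g\) is independent of \(y'\) over \(\Bbbk_0(y)\), so \(\dim(y'/\Bbbk_0(g))=\dim(\fp_s/\fii)\). It follows that \(b\coloneqq g^{-1}g'\) is generic in \(P_s\) over \(\Bbbk_0(g)\). In particular, \(g'\) is \(P_s\)-generic, and \(B\coloneqq\Bbbk_0(b)\) is independent of \(g\).

Lemmas \ref{lem:translate} and \ref{lem:base}.(1) give
\[
\kappa(g')\ge\kappa_B(g')=\kappa_B(g)=\kappa(g).
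\]
In the case of equality, \(B\) is independent of \(F(g')\). Then \(\Gamma g'\) is \(s\)-generic over \(B\) by Lemma \ref{lem:base}.(2), and so is \(\Gamma g\) by Lemma \ref{lem:translate}. This proves (1).

Let \(s,s'\in S(y)\). Since \(r\ge2\), Proposition \ref{prop:generate} shows that \(\Gamma g\) is \(\{s,s'\}\)-generic. It remains so over \(B\) by Lemma \ref{lem:base}.(2). Hence \(\Gamma g'\) is \(\{s,s'\}\)-generic by Lemma \ref{lem:translate}, which proves (2). If \(y\) is stable, then \(\Gamma g\) is stable over \(B\), and (3) follows from Lemma \ref{lem:V}.

For the last statement, apply (3) to a chamber of the common panel which is generic over both given chambers.
\end{proof}

\begin{lemma}\label{lem:long}
For every integer \(a\) there is \(N\) with the following property. If a minimal gallery of length at least \(N\) consists of generic steps and starts at a chamber with \(\kappa\ge a\), then it ends at a stable chamber. In particular, stable chambers exist.
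\end{lemma}

\begin{proof}
By (B1), there is \(N_0\) such that each reduced word of length \(N_0\) contains all elements of \(S\). By Lemma \ref{lem:step}.(1) and \eqref{eq:bound}, \(\kappa\) changes in at most \(D-a\) steps of the gallery. So for large \(N\), it is constant along \(N_0\) consecutive steps.

Each of these steps \((y,y')\), say of type \(s\), satisfies \(s\in S(y)\subseteq S(y')\). All types occur, so the last of these steps ends at a stable chamber. All later chambers are stable by Lemma \ref{lem:step}.(3).

Finally, the Weyl group is infinite and generic steps of every type exist at every chamber. So there are arbitrarily long minimal galleries of generic steps starting at any given chamber.
\end{proof}

\subsection{Generic apartments}

\begin{lemma}\label{lem:apartment}
Any two chambers \(c,c'\) lie in an apartment \(\Sigma\) with the following property. If \(y,y'\in\Sigma\) are adjacent and the wall between them separates \(y'\) from both \(c\) and \(c'\), then \((y,y')\) is a generic step.
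\end{lemma}

\begin{proof}
Let \(\Sigma_0\) be any apartment containing \(c\) and \(c'\). Choose a base \(B\) over which its countably many chambers have representatives. Let \(M\) be the pro-algebraic group fixing \(c\) and \(c'\), let \(b\) be generic in \(M\) over \(B\), and put \(\Sigma=b\Sigma_0\).

Consider \(y,y'\in\Sigma_0\) positioned as in the statement. By (B1), the stabilizer \(M_y\) is transitive on the chambers different from \(y\) in their common panel. As the characteristic is zero, \(\Lie(M_y)\) maps onto the tangent space of this panel at \(y'\).

If \(\delta\in\cD_B\) realizes \(\xi\in\Lie(M_y)\) at \(b\), then \(\delta(by)=0\) and \(\delta(by')=b(\xi\cdot y')\). Hence \(\dim(by'/B(by))\) is the dimension of the panel, and \((by,by')\) is a generic step.
\end{proof}

\begin{proposition}\label{prop:connected}
Any two stable chambers \(c,c'\) are joined by a gallery of stable chambers.
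\end{proposition}

\begin{proof}
Take \(\Sigma\) from Lemma \ref{lem:apartment}, and let \(\Omega\) be the finite set of its walls which separate \(c\) from \(c'\). Call a wall of a chamber \(y\in\Sigma\) \emph{descending} if it separates \(y\) from \(c\). Call \(y\) \emph{initial} if all its descending walls lie in \(\Omega\).

There are only finitely many initial chambers. To see this, fix a point \(v\) in the interior of \(c\) and a bound \(C\) for its distances to the walls in \(\Omega\). If \(y\) is initial, then \(v\) lies in the simplex obtained from \(y\) by moving all its walls outwards by \(C\). The diameter of this simplex does not depend on \(y\).

If \(y\) is not initial, let \(y^-\) be its neighbour across a descending wall outside \(\Omega\). Then \((y^-,y)\) is a generic step and \(y^-\) is closer to \(c\) than \(y\). By induction, every chamber of \(\Sigma\) is the end of a minimal gallery of generic steps which starts at an initial chamber. Since \(\kappa\) is bounded below on the finitely many initial chambers, Lemma \ref{lem:long} shows that all but finitely many chambers of \(\Sigma\) are stable.

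Let \(\Sigma'\) be the set of chambers which meet the exterior of a sufficiently large ball in \(\Sigma\). It consists of stable chambers, and it is gallery connected because \(r\ge2\).

Now prolong a minimal gallery from \(c'\) to \(c\) to a minimal gallery in \(\Sigma\) which reaches \(\Sigma'\). This is possible because the Weyl group is infinite. Each new step crosses a wall away from both \(c\) and \(c'\), so it is generic. By Lemma \ref{lem:step}.(3), \(c\) is joined to \(\Sigma'\) through stable chambers. By symmetry, so is \(c'\).
\end{proof}

\subsection{Proof of Theorem \ref{thm:invariant}}
By Lemma \ref{lem:long}, there is a stable chamber \(c\). Put \(V=V(c)\). By Proposition \ref{prop:connected} and Lemma \ref{lem:step}, \(V(\gamma c)=V(c)\) for all \(\gamma\in\Gamma\). So \(V\) is invariant by \eqref{eq:chamberequiv}. The remaining assertions follow from Proposition \ref{prop:W}, applied to an \(I\)-generic \(g\in c\). \qed

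\section{Geometrization of the invariant subalgebra}\label{sec:geom}

\subsection{Construction of the curve}
For \(\Bbbk'=\Bbbk\) and \(G\) defined over \(\Bbbk\), the next statement is essentially contained in \cite{Ost,Abe1}. We include a proof in the generality needed here. It uses Posner's theorem \cite{Row}: a prime ring satisfying a polynomial identity becomes a finite-dimensional central simple algebra over the quotient field of its center after inverting the non-zero central elements.

\begin{proposition}\label{prop:curve}
Let \(V\subseteq\fg\) be a \(\Bbbk\)-subalgebra such that \(V\cap\fp\) and \(\fg/(V+\fp)\) are finite-dimensional for an \(O\)-lattice \(\fp\subseteq\fg\). Then there are a subfield \(E\subseteq K\), which is the function field of a smooth connected projective curve \(X\) over \(\Bbbk\), and a closed point \(\infty\in X\) such that:
\begin{enumerate}
\item \(K\) is the completion of \(E\) at \(\infty\);
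\item \(\fh\coloneqq EV\) satisfies \(\fh\otimes_EK=\fg\);
\item \(RV\) is a finitely generated module over \(R\coloneqq\mathcal O(X\setminus\{\infty\})\).
\end{enumerate}
\end{proposition}

\begin{proof}
The assumptions on \(V\) hold for all \(O\)-lattices if they hold for one. They imply \(KV=\fg\) and \(\dim V=\infty\).

Let \(\mathcal A\subseteq\End_K(\fg)\) be the unital \(\Bbbk\)-algebra generated by \(\ad V\). Since \(\fg\) is absolutely simple, \(K\mathcal A=\End_K(\fg)\). So \(\mathcal A\) is prime, satisfies a polynomial identity, and has center \(R_0=\mathcal A\cap K\). Let \(E\) be the quotient field of \(R_0\). By Posner's theorem, \(E\mathcal A\) is central simple over \(E\). Hence the surjection \(E\mathcal A\otimes_EK\to\End_K(\fg)\) is an isomorphism. Since \(\ad\fh\subseteq E\mathcal A\), this proves (2).

We have \(R_0V\subseteq V\). Multiplication with a non-zero element of \(V\) embeds \(R_0\) into \(V\) and shows \(\dim(R_0\cap O)<\infty\). If \(R_0\) were contained in \(O\), then \(E\), and by (2) also \(V\), would be finite-dimensional. So there is \(f\in R_0\setminus O\).

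The module \(\bigoplus_{n\ge1}t^{-n}\fp/t^{1-n}\fp\) is finitely generated over the polynomial ring in the leading term of \(f\). The same is then true for its submodule spanned by the leading terms of elements of \(V\). Since \(\dim(V\cap\fp)<\infty\), it follows that \(V\), and hence \(R_0\), is a finite \(\Bbbk[f]\)-module. Therefore, \(E\) is the function field of a curve \(X\) as in the statement, and the valuation of \(K\) defines a pole \(\infty\in X\) of \(f\).

The normalization of \(R_0\) is the ring of functions which are regular outside the poles of \(f\). It contains \(R_0\) with finite codimension, so its intersection with \(O\) is finite-dimensional. By the Riemann--Roch theorem, \(f\) therefore has no pole other than \(\infty\). So the normalization is \(R\), and (3) follows.

Finally, the image of \(\fp\) in the \(E_\infty\)-vector space \(\fg/E_\infty\fh\) is bounded and has finite codimension over \(\Bbbk\). So this space is zero, and (2) gives \(E_\infty=K\).
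\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Apply Proposition \ref{prop:curve} to the algebra \(V\) from Theorem \ref{thm:invariant}. Let \(H\) be the simply connected semisimple \(E\)-group with Lie algebra \(\fh\). Then \(\fh\otimes_EK=\fg\) identifies \(H_K\) with \(G\). The finitely generated \(R\)-module \(RV\) spans \(\fh\). It is \(\Ad(\Gamma)\)-invariant, because \(V\) is invariant and \(\Gamma\) acts \(K\)-linearly. Thus
\[
\Gamma\subseteq\Lambda\coloneqq\{g\in L\mid\Ad(g)RV=RV\},
\]
and \(\Gamma\) is arithmetic. \qed

\subsection{Proof of Theorem \ref{thm:B}}
We keep the notation of the last subsection.

\subsubsection{Proof of (1)}
We use the Riemann--Roch argument from \cite{Abe1} and \cite[Section 4]{Abe2}. We may assume \(P=P_J\). Put \(\fp=\Ad(g)\fp_J\) for the element \(g\) from Theorem \ref{thm:invariant}. Let \(\cV\) be the vector bundle on \(X\) with sections \(RV\) over \(X\setminus\{\infty\}\) and completed stalk \(\fp\) at \(\infty\). It has rank \(\dim G\), and
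\[
\mathrm H^1(X,\cV)=\fg/(RV+\fp).
\]
Since \(\cV\) is a locally free sheaf of Lie algebras, its Killing form takes values in \(\mathcal O_X\). This form is generically non-degenerate, so \(\cV\) embeds into \(\cV^*\) and \(\deg\cV\le0\). The Riemann--Roch theorem over the field of constants of \(X\) now gives
\[
(\mathrm g(X)-1)\dim G\le\dim_\Bbbk\mathrm H^1(X,\cV)\le\dim_\Bbbk(\fg/(V+\fp))\le\dim(\Gamma\backslash L/P).
\]

\subsubsection{Proof of (2)}
If \(\Gamma\) is uniform, so is the discrete group \(\Lambda\). Every conjugate of \(\Lambda\) is then a conjugate by an element of a fixed bounded set. Hence some neighbourhood of \(1\) meets all conjugates of \(\Lambda\) trivially.

Suppose that \(H\) is isotropic. Then some cocharacter \(\chi\) of \(H\) has a non-zero weight vector \(v\in\fh\) of positive weight. After scaling, \(v\in RV\). Since \(v\) is nilpotent and \(RV\) is a Lie algebra over \(\bQ\), the element \(\exp(v)\ne1\) lies in \(\Lambda\). Its conjugates by \(\chi(t^n)\) converge to \(1\), which is a contradiction. \qed

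\section{Non-arithmetic lattices}\label{sec:examples}
If \(\Gamma\) is arithmetic, the eigenvalues of all elements of \(\Ad(\Gamma)\) are algebraic over \(E\). They therefore generate a field of transcendence degree at most one over \(\Bbbk\). In both constructions below, we violate this condition using the algebraic independence of \(t\) and \(\exp(t)\). Let \(o\) denote the base point of \(\SL_n(K)/\SL_n(O)\). A subgroup which is simply transitive on this set is a uniform lattice.

\subsection{Proof of Theorem \ref{thm:C}.(1)}
For \(x\in\Bbbk'\), put \(u_x=\exp(x(x-1)t/2)\) and define
\[
s_x=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}0&tu_x\\u_x^{-1}&0\end{pmatrix}\begin{pmatrix}1&-x\\0&1\end{pmatrix},\qquad s_\infty=\begin{pmatrix}0&1\\t&0\end{pmatrix}.
\]
Then \(s_x^2=t\) and \(\det s_x=-t\) for all \(x\in\mathbb P^1(\Bbbk')\). On the Bruhat--Tits tree, \(s_x\) exchanges \(o\) with its neighbour labeled by \(x\). So the words in the \(s_x\) with no two equal consecutive letters correspond bijectively to the paths without backtracking which start at \(o\).

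Let \(\Gamma\subseteq\SL_2(K)\) be generated by the elements \(t^{-1}s_xs_y\). By the previous paragraph, it is simply transitive on the vertices at even distance from \(o\), that is, on \(\SL_2(K)/\SL_2(O)\). It is tame, because the coefficients of \(s_x\) are polynomial in the coordinates of \(x\). A direct calculation gives
\[
\tr(t^{-1}s_0s_x)=u_x+u_x^{-1}(1-x^2t^{-1}).
\]
The values for \(x=1\) and \(x=2\) are \(2-t^{-1}\) and \(\exp(t)+\exp(-t)(1-4t^{-1})\). They are algebraically independent over \(\Bbbk\). Since \(\tr\Ad(\gamma)=\tr(\gamma)^2-1\), the lattice \(\Gamma\) is not arithmetic. \qed

\subsection{Proof of Theorem \ref{thm:C}.(2)}
We combine transfinite induction with the classical method of producing free products from leading coefficients; compare \cite{Sha}. Call a subgroup of \(\SL_n(K)\) \emph{admissible} if none of its non-trivial elements fixes a point of \(\SL_n(K)/\SL_n(O)\).

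\begin{lemma}\label{lem:free}
Let \(\Gamma\) be admissible and of cardinality less than the continuum, and let \(x\notin\Gamma o\). Then there is \(g\) with \(go=x\) such that \(\Gamma\) and \(g\) generate an admissible group, which is the free product of \(\Gamma\) and \(\langle g\rangle\cong\mathbb Z\).
\end{lemma}

\begin{proof}
Choose \(g_0\) with \(g_0o=x\). The Laurent coefficients of \(g_0\) and of the elements of \(\Gamma\) generate a subfield of \(\Bbbk'\) of cardinality less than the continuum. So there is \(b\in\SL_n(\Bbbk')\) which is Zariski generic over this subfield. Put \(g=g_0b\).

An element of the abstract free product which is not conjugate into \(\Gamma\) is conjugate to a word \(g^{\varepsilon_1}\gamma_1\cdots g^{\varepsilon_q}\gamma_q\) with \(q\ge1\) and \(\varepsilon_j=\pm1\), where \(\gamma_j\ne1\) if \(\varepsilon_j\ne\varepsilon_{j+1}\). Here, indices are read cyclically. It suffices to show that the trace of such a word has a pole. This trace equals \(\tr(b^{\varepsilon_1}h_1\cdots b^{\varepsilon_q}h_q)\), where
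\[
h_j=\gamma_jg_0,\quad\gamma_j,\quad g_0^{-1}\gamma_jg_0,\quad g_0^{-1}\gamma_j
\]
for \((\varepsilon_j,\varepsilon_{j+1})=(+,+),(+,-),(-,+),(-,-)\) respectively.

By our assumptions, no \(h_j\) fixes \(o\). So \(h_j\) has a pole, and its leading coefficient \(\bar h_j\) is non-zero and singular. In particular, \(\bar h_j\) is not a scalar matrix. Since \(b\) is generic, it remains to show that the polynomial
\[
T(\beta)=\tr(\beta^{\varepsilon_1}\bar h_1\cdots\beta^{\varepsilon_q}\bar h_q)
\]
does not vanish identically on \(\SL_n\).

Substitute \(\beta=v\diag(\tau,1,\dots,1,\tau^{-1})w\) with \(v,w\in\SL_n\). The coefficient of \(\tau^q\) in \(T\) is a product of \(q\) matrix entries. In the four cases above, the \(j\)-th factor is
\[
(w\bar h_jv)_{11},\quad(w\bar h_jw^{-1})_{1n},\quad(v^{-1}\bar h_jv)_{n1},\quad(v^{-1}\bar h_jw^{-1})_{nn}.
\]
As \(\bar h_j\) is not scalar, each factor is a non-zero polynomial on the irreducible variety \(\SL_n\times\SL_n\). Hence so is their product.
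\end{proof}

Start with the admissible infinite cyclic group generated by
\[
\gamma_0=\diag(t^{-1},\,t\exp(t),\,\exp(-t),\,1,\dots,1).
\]
Enumerate \(\SL_n(K)/\SL_n(O)\) by the initial ordinal of the continuum. At each stage, apply Lemma \ref{lem:free} if the next point is not yet in the orbit of \(o\), and take unions at limit stages. All intermediate groups have cardinality less than the continuum.

The resulting group is free, admissible and transitive, so it is simply transitive. It is not arithmetic, because \(\Ad(\gamma_0)\) has the algebraically independent eigenvalues \(t^2\exp(t)\) and \(t\exp(-t)\). \qed

\subsection{Outlook}
The group in Theorem \ref{thm:C}.(2) is built with the axiom of choice. We do not know whether tameness in Theorem \ref{thm:A} can be weakened to the assumption that \(\Gamma\) is a Borel set for the topology of coefficient-wise convergence. We have also not addressed the congruence subgroup problem, which here asks whether a tame lattice inside \(\Lambda\) contains a congruence subgroup.

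\appendix
\section{Notations and conventions}\label{sec:notation}

\subsubsection*{Topologies}
For subsets of \(K\), \(L\) and \(\fg\), the words open, closed, discrete and bounded refer to the \(t\)-adic valuation. For loci and for \(\Bbbk\)-points of varieties, we use the usual topology of \(\Bbbk\).

\subsubsection*{Dimensions}
Dimensions of vector spaces, manifolds and subanalytic sets are taken over \(\Bbbk\). The number \(\dim G\) is the dimension of \(G\) as a \(K\)-group.

\subsubsection*{Subanalytic sets}
Subanalytic means globally subanalytic, that is, definable in the field \(\Bbbk\) expanded by all restricted analytic functions. A subanalytic subset of an ind-scheme is a subset of a subscheme of finite type which is subanalytic in affine charts. For families \(\varphi\) and \(\psi\), we write \(\im(\varphi)\) for the image of \(\varphi\) and \(\varphi\psi^{-1}\) for the family \((z,z')\mapsto\varphi(z)\psi(z')^{-1}\).

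\end{document}
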